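\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The Sharp Range of Self-Similar Singularities for $C^{1,\alpha}$ Solutions\\ to the Incompressible Euler Equations on $\R^3$ without Swirl}
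\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Elgindi showed that classical axi-symmetric solutions to the 3D Euler equation without swirl can blow up in a self-similar way. In all known examples of this kind, the length scale collapses like $(1-t)^\gamma$ with $\gamma$ large. We prove that such solutions, with $C^\alpha$ vorticity, exist whenever $3\alpha+2/\gamma<1$ and do not exist when $3\alpha+2/\gamma>1$. In particular, the possible similarity exponents are exactly the numbers $\gamma>2$. Each of our profiles also describes the blow-up of a finite-energy solution.
\end{abstract}

\tableofcontents

\section{Introduction}

Once an equation is known to form singularities, it is natural to ask which singularities it can form. We study this question for the self-similar solutions to the Euler equation discovered by Elgindi \cite{E}. Such a solution comes with two numbers: the H\"older exponent $\alpha$ of the initial vorticity, and the exponent $\gamma$ which governs the collapse and the strength of the final singularity. We determine the set of possible pairs $(\alpha,\gamma)$ up to its boundary, and the set of possible $\gamma$ exactly.

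The earlier constructions are perturbative in a regime where $\gamma$ is large. Here $\gamma$ is given, and the small parameter is the opening angle of a cone around the axis of symmetry. Outside this cone the flow is close, at each scale, to a linear strain, whose strength changes slowly from one scale to the next. Inside the cone there is a jet which is fully non-linear. We control the jet by showing that the pressure is almost constant across it, however large the vorticity is.

\subsection{The Euler equation}

We consider an ideal fluid filling $\R^3$, with no external force:
\begin{equation}\label{Euler}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \Div u=0,\qquad u|_{t=0}=u_0.
\end{equation}
For $0<\alpha<1$ and suitably decaying data, \eqref{Euler} is locally well-posed in $C^{1,\alpha}$ \cite{Gunther,Lich}. The solution continues for as long as the vorticity $\omega=\nabla\times u$ satisfies $\int_0^t|\omega(s)|_{L^\infty}ds<\infty$ \cite{BKM}. A solution is self-similar with exponent $\gamma>0$ if
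\begin{equation}\label{ansatz}
u(x,t)=(1-t)^{\gamma-1}U\Big(\frac{x}{(1-t)^\gamma}\Big),\qquad \omega(x,t)=\frac{1}{1-t}(\nabla\times U)\Big(\frac{x}{(1-t)^\gamma}\Big).
\end{equation}

\subsection{The vorticity equation without swirl}

Let $(r,\varphi,z)$ be cylindrical coordinates. A field is axi-symmetric without swirl if it has the form $u^r(r,z)e_r+u^z(r,z)e_z$. For such solutions the vorticity is parallel to $e_\varphi$, and
\begin{equation}\label{transport}
(\partial_t+u\cdot\nabla)\frac{\omega\cdot e_\varphi}{r}=0.
\end{equation}
As in \cite{E}, we call the field \emph{odd} if $u^r$ is even and $u^z$ is odd in $z$.

\begin{definition}
Let $0<\alpha<1$ and $\gamma>0$. An {\bf $(\alpha,\gamma)$-profile} is a field $U\in C^{1,\alpha}_{loc}(\R^3)$, axi-symmetric without swirl, such that $\nabla\times U\not\equiv0$, $U(x)=o(|x|)$ as $|x|\to\infty$, and \eqref{ansatz} solves \eqref{Euler} for $t<1$.
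\end{definition}

The main theorem of \cite{E} provides an odd profile with $\alpha$ small and $\gamma$ large.

\begin{question}\label{question}
For which pairs $(\alpha,\gamma)$ is there an $(\alpha,\gamma)$-profile?
\end{question}

\subsection{Statement of the Main Theorems}

\begin{theorem}\label{Main}
Let $\alpha>0$ and $\gamma>0$ satisfy
\begin{equation}\label{range}
3\alpha+\frac2\gamma<1.
\end{equation}
Then there is an odd $(\alpha,\gamma)$-profile $U\in C^\infty(\R^3\setminus\{0\})$ with
\[\nabla U\in C^\alpha(\R^3),\qquad |\nabla U(x)|\leq C(1+|x|)^{-1/\gamma},\]
such that $\gamma x+U(x)$ vanishes only at the origin. The solution \eqref{ansatz}, whose initial velocity is $U$, satisfies
\[\lim_{t\to1}\int_0^t|\omega(s)|_{L^\infty}ds=+\infty.\]
As $t\to1$, its vorticity converges locally uniformly on $\R^3\setminus\{0\}$ to a non-zero field which is homogeneous of degree $-1/\gamma$.
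\end{theorem}

The range \eqref{range} is sharp. No parity or sign condition is needed for this.

\begin{theorem}\label{Obstruction}
If $3\alpha+2/\gamma>1$, there is no $(\alpha,\gamma)$-profile. If $3\alpha+2/\gamma=1$, there is no $(\alpha,\gamma)$-profile for which the zeros of $\gamma x+U(x)$ on the axis of symmetry form a set of length zero.
\end{theorem}

\begin{corollary}\label{Cor}
A number $\gamma>0$ is the exponent of an $(\alpha,\gamma)$-profile for some $\alpha>0$ if and only if $\gamma>2$. An $(\alpha,\gamma)$-profile for which $\gamma x+U(x)$ has isolated zeros exists if and only if \eqref{range} holds.
\end{corollary}

Like the solution of \cite{E}, the solutions of Theorem \ref{Main} have infinite energy. They can be localized.

\begin{theorem}\label{Finite}
Assume \eqref{range}, and let $U$ be the profile constructed for Theorem \ref{Main}. There are $T,\mu>0$ and an odd, axi-symmetric, swirl-free $u_0\in C^{1,\alpha}(\R^3)\cap L^2(\R^3)\cap C^\infty(\R^3\setminus\{0\})$, with compactly supported vorticity, whose $C^{1,\alpha}$ solution exists on $[0,T)$ and satisfies
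\[\sup_{x\in\R^3}\big|(T-t)\,\omega\big((T-t)^\gamma x,t\big)-\nabla\times U(x)\big|\leq C(T-t)^\mu.\]
\end{theorem}

\begin{remark}
The solution of \cite{E} develops a singularity $|\omega|\sim|x|^{-\beta}$ with $\beta$ small. Theorem \ref{Main} gives every $0<\beta<\frac{1-3\alpha}{2}$ from $C^{1,\alpha}$ data, and so every $0<\beta<\frac12$ from classical data.
\end{remark}

\begin{remark}
The range in Theorem \ref{Finite} is also sharp up to its boundary. See Proposition \ref{FiniteObstruction}.
\end{remark}

\subsection{Previous works on singularity formation}

Smooth, decaying axi-symmetric flows without swirl are global \cite{UY}. So are those with compactly supported $C^\alpha$ vorticity when $\alpha\geq\frac13$ \cite{Danchin,SWZ}. Elgindi's solution \cite{E} was localized in \cite{EGM}, and a different mechanism for small $\alpha$ was found in \cite{CMZ}. Blow-up for every $\alpha<\frac13$ was proved by Shkoller \cite{Shkoller}, by Chen \cite{ChenI,ChenII}, and by Shao, Wei, Zhang, and Zhang \cite{SWZZ}. Bang and Cheskidov \cite{BC} then gave one datum which works for all $\alpha<\frac13$.

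The closest works to ours are \cite{ChenII} and \cite{SWZZ}, which construct profiles and localize them. In \cite{ChenII}, the profile is built for $\alpha$ close to $\frac13$ and has $\gamma=(\frac83+o(1))/(1-3\alpha)$. This is asymptotically $\frac43$ times the threshold $2/(1-3\alpha)$ in \eqref{range}. In \cite{SWZZ}, which treats all dimensions $\geq3$, profiles are built for every $\alpha<\frac13$ and every $\gamma$ above an unspecified large number depending on $\alpha$. Known restrictions on profiles include those of \cite{Chae,CIV1,CIV2}. In particular, \cite[Proposition 6.1]{CIV2} excludes swirl-free profiles with $\omega/r$ locally bounded. Theorem \ref{Obstruction} is a short argument in this tradition, and the substance of this paper is the matching construction.

Outside the swirl-free class, blow-up from smooth data was obtained by Chen and Hou \cite{CH} in the presence of a boundary, and recently without a boundary in \cite{OpenAI}; see also \cite{ABC,Zheng}. These results do not address Question \ref{question}.

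We use several ideas from other works. The splitting of the Biot--Savart law into a strain and a remainder goes back to \cite{KS} and \cite{E}. From \cite{SWZZ} come the seven-dimensional form of the stream function and the plan of applying Schauder's theorem to the transport and elliptic equations, with the strain at the origin prescribed. A weak-$*$ fixed point argument for planar profiles appears in \cite{HQSZ}. Elliptic equations for the direction and the pressure of a steady planar flow are used in \cite{HN,GXX,GLXX}. Section \ref{Elliptic} combines an axi-symmetric version of them with the method of Piccinini and Spagnolo \cite{PS}. The localization follows the scheme of finite-codimensional stability, as in \cite{MRRS,ChenII,SWZZ}. The new ingredients are the thin jets and the way in which they are controlled.

\subsection{The critical line}

One case of Question \ref{question} is left open. On the line $3\alpha+2/\gamma=1$, we neither construct nor exclude a profile for which $\gamma x+U$ vanishes on a subset of the axis of positive length. This case does not affect Corollary \ref{Cor}.

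\subsection{Organization}

Section \ref{Setup} sets up the problem and explains the mechanism. Section \ref{ObstructionSection} proves Theorem \ref{Obstruction}. Section \ref{Elliptic} contains the estimate for the pressure near the axis. In Section \ref{FixedPoint} we construct a self-similar solution which may contain a linear strain at infinity, and in Section \ref{Apriori} we show that this strain is zero. Section \ref{Regularity} completes the proof of Theorem \ref{Main}, and Section \ref{Localization} proves Theorem \ref{Finite}.

\subsection{Notation}

Odd fields are determined by their values on the closure of the quadrant $\cO=\{r>0,\ z>0\}$, and we write $x=(r,z)$ and $U=(U^r,U^z)$ there. We set
\[\theta=\frac rz,\qquad \Lambda(x)=(r,-2z),\qquad \varrho(x)=\min\{|x|,|x|^{-1}\}.\]
Given $\alpha$ and $\gamma$ as in \eqref{range}, we define
\begin{equation}\label{ad}
a=\frac{1+\alpha\gamma}{1-\alpha},\qquad d=\gamma-2a,\qquad\text{so that}\qquad \alpha=\frac{a-1}{\gamma+a}.
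\end{equation}
Then $a>1$, and \eqref{range} says exactly that $d>0$. There will be a small number $\delta\in(0,\frac1{10})$ depending only on $\alpha$ and $\gamma$, a much smaller number $\eps$, and a length
\[\ell=\tfrac18\exp(-\eps^{-5}).\]
Positive constants $c,C$ may change from line to line. Up to the end of Section \ref{Apriori} they are independent of $\eps$, unless they carry a subscript $\eps$. We write $f\approx g$ when $cg\leq f\leq Cg$.

\section{The Setup}\label{Setup}

\subsection{Self-similar variables}

Let $U$ be divergence-free and axi-symmetric without swirl. Define
\[V=\gamma x+U,\qquad \Omega=\partial_rU^z-\partial_zU^r,\qquad Q=\frac\Omega r.\]
Then $\Div V=3\gamma$ and $\nabla\times U=-\Omega e_\varphi$. After a multiple of $|x|^2$ is absorbed into the pressure, the Euler equation for \eqref{ansatz} reads
\begin{equation}\label{momentum}
V\cdot\nabla V-(2\gamma-1)V+\nabla\Pi=0.
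\end{equation}
Its curl is
\begin{equation}\label{Qeq}
V\cdot\nabla Q=-(1+\gamma)Q.
\end{equation}
In terms of the Bernoulli function $H=\frac12|V|^2+\Pi$, equation \eqref{momentum} is
\begin{equation}\label{Bernoulli}
\nabla H=(2\gamma-1)V+\Omega\,(V^z,-V^r).
\end{equation}

\subsection{Two substitutes for the angle}

Let $U$ be continuous, odd, and divergence-free, and write
\[U=(Ar,-Bz),\qquad v=\frac{V^z}{z}=\gamma-B.\]
By incompressibility,
\begin{equation}\label{psi}
\psi(r,z):=\frac1z\int_0^zA(r,z')\,dz'=\frac1{r^2}\int_0^rB(r',z)\,r'dr'.
\end{equation}
Thus $\psi\in C^1(\cO)$, with $z\partial_z\psi=A-\psi$ and $r\partial_r\psi=B-2\psi$. We will have little control on $A$ near the axis, or on $B$ near the plane $z=0$. For this reason we follow trajectories by means of
\[\Theta=(\gamma-2\psi)\theta^2\qquad\text{and}\qquad \Xi=\frac{\gamma+\psi}{\theta}.\]

\begin{lemma}\label{Identities}
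Let a prime denote the derivative along a trajectory of $V$. Let $Q$ be any positive solution to \eqref{Qeq} along this trajectory. Wherever $\Theta>0$,
\begin{equation}\label{tube}
(\log\Theta)'=\frac{6\psi v}{\gamma-2\psi},\qquad (\log(zQ))'=v-1-\gamma.
\end{equation}
Wherever $\Xi>0$,
\begin{equation}\label{pancake}
(\log\Xi)'=-\frac{3\psi(\gamma+A)}{\gamma+\psi},\qquad \big(\log((rQ)^3\,\Xi)\big)'=-3+\frac{3\gamma(A-\psi)}{\gamma+\psi}.
\end{equation}
\end{lemma}

\begin{proof}
We have $(\log r)'=\gamma+A$, $(\log z)'=v$, and $(\log\theta)'=A+B$. Moreover,
\[\psi'=(\gamma+A)(B-2\psi)+v(A-\psi)=(\gamma-2\psi)(A+B)-3\psi v=(\gamma+\psi)(A+B)-3\psi(\gamma+A).\]
The four identities follow.
\end{proof}

\subsection{The Biot--Savart law}

Suppose that $|\Omega|\leq C(|x|/z)^{1/3}\varrho^c$ on $\cO$. Extend $\Omega$ as an odd function of $z$, put $\omega=-\Omega e_\varphi$, and define
\[U[\Omega](x)=\frac1{4\pi}\int_{\R^3}\omega(y)\times\Big(\frac{x-y}{|x-y|^3}+\frac{y}{|y|^3}\Big)dy,\qquad
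\sigma[\Omega](R)=\frac32\int_{\cO\cap\{|x|>R\}}\frac{r^2z}{|x|^5}\,\Omega\,drdz.\]
The field $U[\Omega]$ is odd and divergence-free, and its curl is $\omega$. We abbreviate $\sigma[\Omega]=\sigma[\Omega](0)$.

\begin{lemma}\label{BS}
With $R=|x|$, we have
\begin{equation}\label{key}
\big|U[\Omega](x)-\sigma[\Omega](R)\Lambda(x)\big|\leq C\int_{|y|<2R}\frac{|\omega(y)|}{|x-y|^2}dy+CR^2\int_{|y|>R}\frac{|\omega(y)|}{|y|^4}dy.
\end{equation}
If $\Omega\geq0$ on $\cO$, then the function $\psi$ associated with $U[\Omega]$ is non-negative.
\end{lemma}

\begin{proof}
By symmetry, the term $y/|y|^3$ contributes nothing on $\{|y|<2R\}$. On $\{|y|>2R\}$ we expand the kernel to first order in $x$, with remainder $O(R^2|y|^{-4})$. By symmetry the linear term is a multiple of $\Lambda$. The multiple is $\sigma[\Omega](2R)$, as one sees by differentiating the axial velocity $-\frac12\iint\Omega\,r'^2(r'^2+(z-z')^2)^{-3/2}dr'dz'$ at $z=0$. Replacing $2R$ by $R$ costs no more than the last term in \eqref{key}.

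For the second statement, note as in \cite{SWZZ} that
\[-\Big(\partial_{rr}+\frac3r\partial_r+\partial_{zz}+\frac2z\partial_z\Big)\psi=\frac{\Omega}{rz}.\]
Hence, for $\Omega\in C_c^\infty(\cO)$, $\psi$ is the Newtonian potential of $\Omega/(rz)$ in $\R^4\times\R^3$. The general case follows by approximation.
\end{proof}

We will often use \eqref{key} together with the bound
\begin{equation}\label{third}
\int_{|x-y|<\rho}|x-y|^{-2}|y_3|^{-1/3}dy\leq C\rho^{2/3}.
\end{equation}

\subsection{The mechanism}\label{Mechanism}

This subsection is heuristic and is not used in the proofs. In a pure strain $U=\sigma\Lambda$, along a trajectory with time $\tau$,
\[r\sim e^{(\gamma+\sigma)\tau},\qquad z\sim e^{(\gamma-2\sigma)\tau},\qquad \Omega\sim e^{(\sigma-1)\tau}.\]
If $\sigma=a$, all trajectories come out of the origin and $\Omega\sim r^\alpha$. So we need a strain which rises from $0$ at infinity to $a$ at the origin. We would like to produce it with a little vorticity on each of very many scales.

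The difficulty is that trajectories approach the axis as $\tau$ decreases. There the vorticity induces an axial velocity of relative size $\theta\Omega\sim e^{(4\sigma-1)\tau}$. On the scales where $\sigma<\frac14$, this grows toward the origin and cannot stay small. A jet forms. If the jet is thin and feels the pressure of the surrounding strain, then \eqref{Bernoulli} gives, for $v=f(z)$ along a trajectory,
\begin{equation}\label{jet}
zff'=-(f-v_0)(f-v_1),\qquad v_0=\gamma-2\sigma,\quad v_1=\gamma-1+2\sigma.
\end{equation}
Thus the jet saturates at $v_1\geq\gamma-1$ and creates no stagnation point. Since $\gamma>2$, the speeds inside and outside the jet differ by a factor less than $2$. This turns out to be enough to prove that the jet does feel the surrounding pressure.

\section{The Obstruction}\label{ObstructionSection}

In this section constants may depend on the solution.

\begin{proof}[Proof of Theorem \ref{Obstruction}]
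Let $U$ be an $(\alpha,\gamma)$-profile and let $\Phi_s$ be the flow of $V$ on $\R^3$. Since $V\in C^1$ and $Q$ is continuous off the axis, \eqref{Qeq} holds along trajectories. Choose a bounded set $G$ of positive volume on which $|Q|\geq c$. Choose a ball $B_R\supset G$ with $V\cdot x>0$ on its boundary, so that $\Phi_{-s}(G)\subset B_R$ for $s\geq0$.

The vorticity vanishes on the axis, so $|Q|\leq Cr^{\alpha-1}$ on $B_R$. On the other hand, $|Q|\geq ce^{(1+\gamma)s}$ on $\Phi_{-s}(G)$. Therefore
\begin{equation}\label{squeeze}
r\leq Ce^{-\nu s}\quad\text{on }\Phi_{-s}(G),\qquad \nu=\frac{1+\gamma}{1-\alpha}.
\end{equation}
The volume of $\Phi_{-s}(G)$ is $e^{-3\gamma s}|G|$. Hence $2\nu\leq3\gamma$, which is the inequality $3\alpha+2/\gamma\leq1$.

Suppose now that $2\nu=3\gamma$. Let $f(z)=V^z(0,z)$, and let $z_s(x)$ be the height of $\Phi_{-s}(x)$. By \eqref{squeeze}, $\partial_sz_s=-f(z_s)+O(e^{-\nu s})$ on $G$. Multiplying by $f(z_s)$ and integrating gives $\int_0^\infty f(z_s)^2ds\leq C$ on $G$. So for each $\eta>0$ there is a time $s$ at which $|f(z_s)|\leq\eta$ on half of $G$. Comparing volumes again, we get
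\[|G|\leq C\,\big|\{z\in[-R,R]:|f(z)|\leq\eta\}\big|.\]
Letting $\eta\to0$, we see that the zero set of $f$ has positive length.
\end{proof}

\begin{proposition}\label{FiniteObstruction}
Let $u$ be a $C^{1,\alpha}$ solution on $[0,T)$, axi-symmetric without swirl, with compactly supported initial vorticity. If $(T-t)\omega((T-t)^\gamma\,\cdot\,,t)$ converges locally uniformly to a non-zero limit as $t\to T$, then $3\alpha+2/\gamma\leq1$.
\end{proposition}

\begin{proof}
The set $\{|\omega|/r>\lambda\}$ has volume at most $C\lambda^{-2/(1-\alpha)}$ at $t=0$, and hence at all times by \eqref{transport}. For $\lambda=c(T-t)^{-1-\gamma}$ and $t$ close to $T$, its volume is at least $c(T-t)^{3\gamma}$. Thus $2\nu\leq 3\gamma$.
\end{proof}

\section{Elliptic Estimates near the Axis}\label{Elliptic}

\subsection{A convex set of velocity fields}

From now on we assume \eqref{range}. Let $X$ be the Banach space of continuous, odd, divergence-free, axi-symmetric fields without swirl for which
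\[|U|_X=\sup_{x\neq0}\frac{|U(x)|}{|x|}<\infty.\]

\begin{definition}
$\cK$ is the set of $U\in X$ with the following properties.
\begin{enumerate}
\item[(K1)] $|U|_X\leq2\gamma$.
\item[(K2)] $\frac d2\leq v\leq\gamma+\frac12$ where $\theta\leq3$, and $|A-\psi|\leq\frac12$ where $\theta\geq1$.
\item[(K3)] If $z_0>0$ and $x,x'$ lie within distance $\delta z_0$ of $(0,z_0)$, then
\[|V^r(x)|\leq2\gamma\delta z_0\qquad\text{and}\qquad V^z(x)\leq\tfrac52V^z(x').\]
\item[(K4)] $|v-d|\leq\delta$ where $\theta\leq3$ and $z\leq\ell$.
\end{enumerate}
\end{definition}

After dividing (K3) by $z_0$, each condition is a family of inequalities for affine functionals on $X$ whose linear parts have bounded norms. So $\cK$ is closed and convex, and a field which satisfies all the inequalities with a uniform margin is an interior point. Since $2a<\gamma$, the field $a\Lambda$ is an interior point.

\subsection{The pressure and the slope}

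The next proposition is the main estimate of the paper. It requires no bound on the vorticity.

\begin{proposition}\label{Pressure}
Let $\delta$ be small, depending on $\alpha$ and $\gamma$. Suppose that $U\in\cK$ is smooth and solves \eqref{momentum} in $\R^3\setminus\{0\}$. Then, where $\theta\leq\delta/4$,
\[|V^r(r,z)|\leq C\theta^{1/18}z,\qquad |\Pi(r,z)-\Pi(0,z)|\leq C\theta^{1/18}z^2.\]
\end{proposition}

We will use the local boundedness theorem \cite[Theorem 8.17]{GT} in the following form. Suppose that $\Div(\mathsf a\nabla f+\mathsf bf)=\Div \mathsf g$ in a planar disc of radius $\rho$, with $\mathsf a\approx1$ and $|\mathsf b|\leq C/\rho$. Then, on the concentric disc of radius $\rho/2$,
\begin{equation}\label{DG}
|f|\leq C\big(\rho^{-1}|f|_{L^2}+\rho\,|\mathsf g|_{L^\infty}\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{Pressure}]
We use only (K1)--(K3), which are scale invariant, so we may take $z=1$. Let $D_\rho$ be the half-disc in $\{r>0\}$ with center $(0,1)$ and radius $\rho\leq\delta$, and let $\Gamma_\rho$ be its circular boundary. In this proof, divergences and integrals are those of the $(r,z)$-plane.

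\medskip
\emph{Step 1: A first order system.} On $D_\delta$ set
\[m=\frac{V^r}{V^z},\qquad n=rm,\qquad w=(V^z)^2.\]
Then $w\approx1$, $\sup w\leq\frac{25}4\inf w$, and $M:=\sup|m|\leq8\gamma\delta/d$. Using $\partial_rV^r+V^r/r+\partial_zV^z=3\gamma$, we find
\[w\Big(\partial_rm+\frac mr\Big)=3\gamma V^z-V\cdot\nabla V^z,\qquad w\Big(\partial_zm-\frac{m^2}r\Big)=V\cdot\nabla V^r-3\gamma V^r.\]
With \eqref{momentum}, this gives
\begin{equation}\label{CR}
F:=(\partial_z\Pi,-\partial_r\Pi)=\frac wr\big(\nabla n-m^2e_z\big)-(\gamma+1)(V^z,-V^r).
\end{equation}
Since $\Div F=0$ and $n=O(r^2)$ at the axis,
\begin{equation}\label{byparts}
\int_{D_\rho}F\cdot\nabla n=\int_{\Gamma_\rho}n\,F\cdot\nu,
\end{equation}
where $\nu$ is the outer normal. We will apply this to
\[E(\rho)=\int_{D_\rho}\frac{w|\nabla n|^2}{r},\qquad E'(\rho)=\int_{\Gamma_\rho}\frac{w|\nabla n|^2}r.\]

\emph{Step 2: Hardy inequalities.} Let $\partial_\parallel$ be the unit tangential derivative on $\Gamma_\rho$. We have
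\begin{equation}\label{Hardy}
\int_{D_\rho}\frac{n^2}{r^3}\leq\int_{D_\rho}\frac{(\partial_rn)^2}{r},\qquad
\int_{\Gamma_\rho}\frac{n^2}{r}\leq\frac{\rho^2}2\int_{\Gamma_\rho}\frac{(\partial_\parallel n)^2}{r},\qquad
\int_{\Gamma_\rho}\frac{n^2}{r^3}\leq\int_{\Gamma_\rho}\frac{(\partial_\parallel n)^2}{r}.
\end{equation}
The first is Hardy's inequality on horizontal segments. In the variable $t=(z-1)/\rho$, the other two are
\[\int_{-1}^1\frac{2n^2}{1-t^2}dt\leq\int_{-1}^1(\partial_tn)^2dt,\qquad \int_{-1}^1\frac{n^2}{(1-t^2)^2}dt\leq\int_{-1}^1(\partial_tn)^2dt.\]
They follow from $\int(\partial_tn)^2+\int n^2f''/f=\int f^2(\partial_t(n/f))^2\geq0$, with $f=1-t^2$ and $f=\sqrt{1-t^2}$ respectively. Inserting the weight $w$ on both sides of any inequality in \eqref{Hardy} costs a factor $\frac{25}{4}$.

\medskip
\emph{Step 3: Decay of $E$.} By \eqref{CR} and the first inequality in \eqref{Hardy}, the left side of \eqref{byparts} is at least
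\begin{equation}\label{left}
\big(1-\tfrac52M\big)E-C\rho^{3/2}E^{1/2}.
\end{equation}
The main term on the right side is bounded by
\[\int_{\Gamma_\rho}\frac{w|n||\partial_\nu n|}r\leq\frac52\cdot\frac{\rho}{\sqrt2}\Big(\int_{\Gamma_\rho}\frac{w(\partial_\parallel n)^2}r\Big)^{1/2}\Big(\int_{\Gamma_\rho}\frac{w(\partial_\nu n)^2}r\Big)^{1/2}\leq\frac{5}{4\sqrt2}\,\rho E'.\]
For the other two terms we have
\[\int_{\Gamma_\rho}\frac{w|n|m^2}{r}\leq M\rho\int_{\Gamma_\rho}\frac{wn^2}{r^3}\leq\frac{25}4M\rho E',\qquad \int_{\Gamma_\rho}|n||V|\leq C\rho^2(E')^{1/2}.\]
Now $\frac5{4\sqrt2}<\frac9{10}$. If $\delta$, and hence $M$, is small, Young's inequality gives
\begin{equation}\label{Morrey}
E\leq\tfrac9{10}\rho E'+C\rho^3.
\end{equation}

We also need a starting bound. Since $|n|\leq r$, the right side of \eqref{byparts} is at most $C\int_{\Gamma_\rho}(|\nabla n|+1)$. With \eqref{left}, this gives $E\leq C_0(1+(E')^{1/2})$. If $E(\delta/2)\geq2C_0$, then $E'\geq E^2/(4C_0^2)$ on $(\delta/2,\delta)$, and integration gives $E(\delta/2)\leq8C_0^2/\delta$. So $E(\delta/2)\leq C$ in either case. By \eqref{Morrey}, $(\rho^{-10/9}E)'\geq-C$, and therefore
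\begin{equation}\label{decay}
E(\rho)\leq C\rho^{10/9}\qquad\text{for }\rho\leq\delta/2.
\end{equation}

\emph{Step 4: Pointwise bounds.} Let $\rho\leq\delta/4$ and let $\Delta$ be the disc with center $(\rho,1)$ and radius $\rho/2$. From \eqref{decay}, \eqref{Hardy}, and \eqref{CR},
\[\rho^{-1}|n|_{L^2(\Delta)}\leq C\rho^{1+1/18},\qquad|\nabla\Pi|_{L^2(\Delta)}\leq C\rho^{1/18}.\]
Taking the divergence of \eqref{CR}, and then solving \eqref{CR} for $\nabla n$ and taking the curl, we obtain
\[\Div\Big(\frac{\rho w}r\big(\nabla n-\frac mr\,n\,e_z\big)\Big)=\Div \mathsf g_1,\qquad \Div\Big(\frac r{\rho w}\nabla\Pi\Big)=\Div \mathsf g_2\]
on $\Delta$, with $|\mathsf g_1|\leq C\rho$ and $|\mathsf g_2|\leq C(1+m^2/\rho)$. By \eqref{DG}, the first equation gives $|m|\leq C\rho^{1/18}$ on $\frac12\Delta$. Now apply \eqref{DG} on $\frac12\Delta$ to $\Pi$ minus its mean, and use the Poincar\'e inequality. This shows that the oscillation of $\Pi$ on $\frac14\Delta$ is at most $C\rho^{1/18}$. Summing over $\rho=(7/8)^jr$, $j\geq0$, completes the proof.
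\end{proof}

\section{The Fixed Point Problem}\label{FixedPoint}

\subsection{The transport equation}

Call $U$ \emph{admissible} if $U\in\cK$, $\psi\geq0$, and $U$ is locally log-Lipschitz in $\cO$. We first describe the trajectories of $V$ for such a field, using (K1), (K2), \eqref{psi}, and Lemma \ref{Identities}.

Where $\theta\leq3$, we have $\frac d2\leq\gamma-2\psi\leq\gamma$, so that
\begin{equation}\label{mono1}
\Theta\approx\theta^2,\qquad0\leq(\log\Theta)'\leq C,\qquad(\log z)'\approx1.
\end{equation}
Where $\theta\geq1$, we have $0\leq\psi\leq C$ and $A\geq-\frac12$, so that
\begin{equation}\label{mono2}
\Xi\approx\theta^{-1},\qquad-C\leq(\log\Xi)'\leq0,\qquad(\log r)'\approx1.
\end{equation}
Thus trajectories are unique, they stay in $\cO$ for all real times, and $\max\{z,r/2\}$ increases exponentially along them. Also, $\Xi\leq\gamma/2$ when $\theta=3$, while $\Xi\geq\gamma$ when $\theta=1$. So a trajectory which has reached $\theta=3$ stays in $\{\theta>1\}$ afterwards.

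Define the jet region and its boundary by
\[\cJ=\{x\in\cO:\theta<3,\ z+\eps^{-2}\Theta<1\},\qquad\Sigma=\{x\in\cO:\theta<3,\ z+\eps^{-2}\Theta=1\}.\]
On both sets $\theta\leq C\eps$. Since $\partial_r\Theta=2rv/z^2>0$, the curve $\Sigma$ is a $C^1$ graph over $0<z<1$. The function $z+\eps^{-2}\Theta$ has positive derivative along trajectories in $\{\theta<3\}$. Hence every trajectory in $\cJ$ leaves it transversally through $\Sigma$, and no trajectory enters $\cJ$.

Fix $h\in C_c^\infty((\ell,1))$ with $0\leq h\leq1$ and $h=1$ on $[2\ell,\frac12]$. Let $Q$ solve \eqref{Qeq} along trajectories with
\[zQ=h(z)\quad\text{on }\Sigma,\]
and set $Q=0$ on trajectories which miss $\Sigma$. We write $\mathsf T[U]=rQ$.

\begin{lemma}\label{TransportLemma}
Let $\delta$ be small. There is $c_0\in(0,1)$ such that, for every admissible $U$, the non-negative function $\Omega=\mathsf T[U]$ has the following properties.
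\begin{enumerate}
\item[(a)] Outside $\cJ$, we have $\Omega\leq C(|x|/z)^{1/3}(1+|x|)^{-c_0}$, and $\Omega=0$ if $|x|\leq\ell$.
\item[(b)] In $\cJ$, we have $\Omega\leq C_\eps z^{c_0}$. If in addition $\Omega\neq0$ and $z\leq\ell$, then $\theta\leq C\eps(z/\ell)^{c_0}$.
\item[(c)] $\sigma[\Omega]\geq c/\eps$.
\end{enumerate}
If $U_j\to U$ in $X$ and all these fields are admissible, then $\mathsf T[U_j]\to\mathsf T[U]$ pointwise.
\end{lemma}

\begin{proof}
(a) Let $\tau\geq0$ be the time elapsed since crossing $\Sigma$. Until $\theta$ reaches $3$, \eqref{tube} and (K2) give $\Omega=\theta\,zQ\leq3e^{-\tau/2}$. From then on, \eqref{pancake} and (K2) give $(\log(\Omega^3\Xi))'\leq-\frac32$, so $\Omega\leq C\theta^{1/3}e^{-\tau/2}$. By (K1), $|x|\leq Ce^{3\gamma\tau}$. This proves the bound. If $\Omega\neq0$, the crossing took place above height $\ell$, so $|x|\geq\max\{z,r/2\}>\ell$.

(b) A point of $\cJ$ with $z\geq\ell$ reaches $\Sigma$ within time $C_\eps$, so $\Omega\leq C_\eps$ there. If $z\leq\ell$ and $\Omega\neq0$, the trajectory stays in $\cJ$ up to height $\ell$. On this part of it, (K4) and \eqref{psi} give $|v-d|\leq\delta$ and $|\psi-a|\leq\delta$. By \eqref{tube},
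\[(\log\Theta)'=6a+O(\delta),\qquad\big(\log(zQ\,\Theta^{1/2})\big)'=a-1+O(\delta).\]
Both rates are bounded below by a positive constant when $\delta$ is small. Since $\Omega\approx zQ\,\Theta^{1/2}$ and $(\log z)'\approx1$, the claims follow.

(c) Consider the points with $\theta<3$, $2\ell\leq z\leq\frac14$, and $\frac12\leq\eps^{-2}\Theta\leq\frac34$. They reach $\Sigma$ in forward time at a height in $[2\ell,\frac12]$. As $zQ$ decreases along the way, $zQ\geq1$ at these points, and so $\Omega\geq c\eps$. At height $z$ they fill an interval of length at least $c\eps z$ on which $r\approx\eps z$. Therefore
\[\sigma[\Omega]\geq c\eps^4\int_{2\ell}^{1/4}\frac{dz}z=\frac c\eps.\]

Finally, let $U_j\to U$ and fix $x\in\cO$. By uniqueness for the limiting ODE, the trajectories through $x$ converge on bounded time intervals. Also $\Theta_j\to\Theta$ locally uniformly. If the limiting trajectory meets $\Sigma$, transversality shows that the crossing times and points converge. If $\mathsf T[U_j](x)\neq0$ along a subsequence, then the crossing points lie in a compact subset of $\cO$ and the crossing times are bounded, so the limiting trajectory does meet $\Sigma$. These two facts give the convergence.
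\end{proof}

\subsection{Choosing the amplitude}

Equation \eqref{Qeq} is linear in $Q$, and $\Lambda$ has no vorticity. We may therefore multiply the vorticity by a constant and add a multiple of $\Lambda$ to the velocity in order to stay in $\cK$. A fixed point will still be an exact solution.

\begin{proposition}\label{Existence}
For every small $\eps$, there are $b\geq0$, $0<\kappa\leq C\eps$, and an admissible field $U$ such that
\begin{equation}\label{fixed}
U=b\Lambda+U[\Omega],\qquad\Omega=\kappa\,\mathsf T[U],\qquad b+\sigma[\Omega]=a.
\end{equation}
The field $U$ is smooth and solves \eqref{momentum} in $\R^3\setminus\{0\}$. If $U$ is an interior point of $\cK$, then $b=0$.
\end{proposition}

\begin{proof}
Let $\cS$ be the set of measurable functions on $\cO$ with
\[0\leq\Omega\leq C_\eps(|x|/z)^{1/3}\varrho^{c_0}.\]
By Lemma \ref{TransportLemma} we can choose $C_\eps$ so that $\mathsf T[U]\in\cS$ for every admissible $U$. In the weak-$*$ topology of the corresponding weighted $L^\infty$ space, $\cS$ is convex, compact, and metrizable.

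The functional $\sigma[\Omega]$ is continuous on $\cS$, and so is the map $\Omega\mapsto U[\Omega]\in X$. Indeed, by \eqref{third} the fields $U[\Omega]$ are locally equicontinuous, so weak-$*$ convergence of $\Omega$ implies locally uniform convergence of $U[\Omega]$. Near zero and infinity, \eqref{key} gives
\begin{equation}\label{ends}
|U[\Omega]-\sigma[\Omega]\Lambda|\leq C_\eps|x|^{1+c_0},\qquad|U[\Omega]|\leq C_\eps|x|^{1-c_0}.
\end{equation}

Let $\mathfrak p$ be the Minkowski functional of $\cK-a\Lambda$. It is continuous on $X$, because $a\Lambda$ is an interior point of $\cK$. For $\Omega\in\cS$ define
\begin{equation}\label{kappa}
\frac1{\kappa}=\max\Big\{1,\ \frac{\sigma[\Omega]}a,\ \mathfrak p\big(U[\Omega]-\sigma[\Omega]\Lambda\big)\Big\},\qquad U_\Omega=a\Lambda+\kappa\big(U[\Omega]-\sigma[\Omega]\Lambda\big).
\end{equation}
Then $U_\Omega\in\cK$, and $U_\Omega=b\Lambda+U[\kappa\Omega]$ with $b=a-\kappa\sigma[\Omega]\geq0$. By Lemma \ref{BS}, its $\psi$ is non-negative. It is locally log-Lipschitz in $\cO$, since its vorticity is locally bounded there. So $U_\Omega$ is admissible.

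By Lemma \ref{TransportLemma} and dominated convergence, $\Omega\mapsto\mathsf T[U_\Omega]$ is a continuous map of $\cS$ into itself. The Schauder--Tychonoff theorem gives a fixed point $\Omega_*$. Then $U=U_{\Omega_*}$ and $\Omega=\kappa\Omega_*$ satisfy \eqref{fixed}, and $\kappa\leq a/\sigma[\Omega_*]\leq C\eps<1$ by Lemma \ref{TransportLemma}(c). If $U$ is interior to $\cK$, then $\mathfrak p(U-a\Lambda)<1$. In that case neither the first nor the third entry in \eqref{kappa} attains the maximum. So $\kappa\sigma[\Omega_*]=a$, which means that $b=0$.

It remains to prove smoothness. In each annulus, $\Omega$ is supported in a compact subset of $\cO$, on which the time needed to reach $\Sigma$ is bounded. The flow of a log-Lipschitz field is H\"older continuous on bounded time intervals, and $\Sigma$ is a transversal $C^1$ curve. So $\Omega$ is locally H\"older continuous. If $\Omega$ has $j$ locally H\"older continuous derivatives, then $U$, the flow, and $\Sigma$ have $j+1$, and hence so does $\Omega$. Thus $U$ is smooth in $\R^3\setminus\{0\}$. This set is simply connected, so \eqref{Qeq} implies \eqref{momentum} there.
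\end{proof}

\section{A-priori Estimates}\label{Apriori}

Let $U$, $\Omega$, and $b$ be given by Proposition \ref{Existence}. We will show that $U$ is an interior point of $\cK$ when $\eps$ is small. The strain at scale $R$ is
\[\bar\sigma(R)=b+\sigma[\Omega](R).\]
It is non-increasing, takes values in $[0,a]$, and satisfies $\bar\sigma(0)=a$.

\subsection{Outside the jet}

\begin{lemma}\label{Outside}
We have $\bar\sigma(R)-\bar\sigma(2R)\leq C\eps$ for all $R>0$, and $a-\bar\sigma(\ell)\leq C\eps$. Moreover,
\begin{equation}\label{outer}
|U(x)-\bar\sigma(|x|)\Lambda(x)|\leq C\eps^{1/2}|x|\qquad\text{where }\theta\geq\eps^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Split $\omega=\omega_1+\omega_2$, where $\omega_1$ is the part carried by $\cJ$ and its reflection. By Lemma \ref{TransportLemma}(a) and the bound on $\kappa$,
\begin{equation}\label{small}
|\omega_2|\leq C\eps(|x|/|z|)^{1/3},\qquad\omega_2=0\ \text{ for }|x|\leq\ell.
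\end{equation}
By Stokes' theorem and (K1), the integral of $\Omega\,drdz$ over $[0,R]\times[R,2R]$ is at most $CR^2$. Since $\Omega\geq0$, and $r\leq C\eps z$ in $\cJ$, it follows that
\begin{equation}\label{mass}
\int_{R<|y|<2R}|\omega_1|\,dy\leq C\eps R^3.
\end{equation}
When $2R\leq\ell$, Lemma \ref{TransportLemma}(b) improves \eqref{mass} by a factor $(R/\ell)^{c_0}$. These bounds give both statements about $\bar\sigma$.

Now insert \eqref{small} and \eqref{mass} into \eqref{key}. A point with $\theta\geq\eps^{1/4}$ and $|x|=R$ is at distance at least $c\eps^{1/4}R$ from the support of $\omega_1$. So $\omega_1$ contributes at most $C\eps^{1/2}R$. By \eqref{third}, $\omega_2$ contributes at most $C\eps R$.
\end{proof}

\subsection{Inside the jet}

We write $o(1)$ for quantities which tend to zero with $\eps$, uniformly in space.

\begin{lemma}\label{Inside}
Where $\theta\leq3$,
\[\min\{\gamma-2\bar\sigma(z),\ \gamma-1\}-o(1)\leq v\leq\gamma-2\bar\sigma(z)+o(1).\]
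\end{lemma}

\begin{proof}
For $\theta\geq\eps^{1/4}$ this follows from Lemma \ref{Outside}. Consider any sequence $\eps_j\to0$, corresponding solutions, and points $x_j$ with $0<\theta(x_j)\leq\eps_j^{1/4}$. Rescale the $j$-th solution so that $x_j$ has height $1$, and pass to a subsequence along which $\bar\sigma_j(1)\to\sigma\in[0,a]$. Define $v_0$ and $v_1$ as in \eqref{jet}. Since $v_1\geq\gamma-1$, it suffices to show that, along a further subsequence, $V_j^z(x_j)$ has a limit in $[\min\{v_0,v_1\},v_0]$.

\medskip
\emph{Step 1: The limiting pressure.} By Lemma \ref{Outside} and \eqref{small},
\[V_j\to V_\infty=((\gamma+\sigma)r,\ v_0z),\qquad\Omega_j\to0,\]
locally uniformly in $\cO$. By \eqref{Bernoulli}, after adding constants to the pressures,
\[H_j\to H_\infty=\frac{2\gamma-1}2\big((\gamma+\sigma)r^2+v_0z^2\big),\qquad\Pi_j\to\Pi_\infty=H_\infty-\tfrac12|V_\infty|^2\]
in the same sense. By Proposition \ref{Pressure}, the convergence of $\Pi_j$ is locally uniform on $\{r\geq0,\ z>0\}$, axis included. Note that $\Pi_\infty(0,z)=\frac12v_0v_1z^2$.

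\medskip
\emph{Step 2: The upper bound.} Since $\Omega_j\geq0$ and $V_j^z>0$, \eqref{Bernoulli} gives $\partial_rH_j\geq-C$ on $[0,1]\times\{1\}$. Hence $\limsup H_j(x_j)\leq H_\infty(\rho,1)+C\rho$ for every $\rho\in(0,1)$. Letting $\rho\to0$ and subtracting the pressure, we get $\limsup|V_j(x_j)|\leq v_0$.

\medskip
\emph{Step 3: The lower bound.} Follow the trajectory of $V_j$ forward from $x_j$, with the height $z\geq1$ as parameter. By \eqref{mono1}, $\theta\to0$ on it, uniformly for bounded $z$. By Proposition \ref{Pressure}, the same is true of $V_j^r$. On this trajectory \eqref{Bernoulli} gives
\[\frac{dH_j}{dz}=(2\gamma-1)\frac{|V_j|^2}{V_j^z},\]
which is locally bounded. So a subsequence of $H_j$ converges locally uniformly on $[1,\infty)$. As $\Pi_j$ also converges, $V_j^z$ tends to a function $zf(z)$, with $f\geq d/2$ and
\[\frac d{dz}\Big(\frac{z^2f^2}2+\frac{v_0v_1z^2}{2}\Big)=(2\gamma-1)zf.\]
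Since $v_0+v_1=2\gamma-1$, this is equation \eqref{jet}. Suppose that $f(1)<\min\{v_0,v_1\}$. Then $f$ decreases and $zf'$ stays below a negative constant for all $z\geq1$. This contradicts $f\geq d/2$.
\end{proof}

\subsection{Removing the strain at infinity}

\begin{proposition}\label{bzero}
If $\eps$ is small enough, then $U$ is an interior point of $\cK$. Consequently $U=U[\Omega]$ and $\sigma[\Omega]=a$.
\end{proposition}

\begin{proof}
We check that each condition holds with a uniform margin. Use \eqref{outer} for $\theta\geq\eps^{1/4}$, Proposition \ref{Pressure} for $\theta\leq\eps^{1/4}$, and Lemma \ref{Inside}. Since $d<\gamma-1$, we get
\begin{equation}\label{summary}
V^r=(\gamma+\bar\sigma(z))r+o(1)z,\qquad d-o(1)\leq v\leq\gamma+o(1)\qquad\text{where }\theta\leq3.
\end{equation}

(K1) By \eqref{outer} and \eqref{summary}, $|U|_X\leq2a+o(1)<\gamma$.

(K2) The first part follows from \eqref{summary}. Where $\theta\geq1$, Lemma \ref{Outside} gives $A=\bar\sigma(r)+o(1)$. Hence $A-\psi=o(1)$ there, by \eqref{psi}.

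(K3) By \eqref{summary}, $|V^r(x)|\leq(\frac32\gamma\delta+o(1))z_0$. Let $v_0=\gamma-2\bar\sigma(z_0)\in[d,\gamma]$. Because $\gamma>2$, we have $\min\{v_0,\gamma-1\}\geq v_0/2$. Lemmas \ref{Outside} and \ref{Inside} give
\[\frac{\frac52V^z(x')-V^z(x)}{z_0}\geq\Big(\frac54(1-\delta)-(1+\delta)\Big)v_0-o(1)\geq\frac d{40}-o(1).\]

(K4) For $z\leq\ell$, Lemma \ref{Outside} gives $\gamma-2\bar\sigma(z)=d+o(1)<\gamma-1$. So $v=d+o(1)$ by Lemma \ref{Inside}.

Thus $U$ is interior to $\cK$, and Proposition \ref{Existence} gives $b=0$.
\end{proof}

\section{Regularity and Decay of the Profile}\label{Regularity}

We now fix $\eps$ as in Proposition \ref{bzero}, and allow all constants to depend on it.

\subsection{Coordinates along the trajectories}

Let $I\subset(\ell,1)$ be a compact interval whose interior contains $\supp h$. Let $\cT$ be the union of the trajectories which cross $\Sigma$ at a height $\xi\in I$, and let $\tau$ be the time since the crossing. Then $(\xi,\tau)\in I\times\R$ are smooth coordinates on $\cT$. The vorticity is supported in $\cT$, where
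\begin{equation}\label{Qform}
Q=e^{-(1+\gamma)\tau}k(\xi),\qquad k(\xi)=\kappa h(\xi)/\xi.
\end{equation}
For $\tau\leq0$, \eqref{mono1} gives $c|x|^C\leq\theta\leq C$. For $\tau\geq0$, \eqref{ends} gives $\psi\leq C|x|^{-c_0}$, which is integrable in $\tau$. So \eqref{pancake} bounds $\theta$ from above. The monotonicity of $\Theta$, and the fact that a trajectory cannot return from $\theta=3$ to $\theta=1$, bound it from below. Thus
\begin{equation}\label{cone}
c\min\{1,|x|\}^C\leq\theta\leq C\qquad\text{on }\cT.
\end{equation}

For $x=(r,z)\in\cT$ and a function space $Z$, let $[f]_Z(x)$ be the $Z$-norm of $f(x+r\,\cdot)$ on a disc of small fixed radius. We write $LL$ for the log-Lipschitz functions. Let $S=r\partial_r+z\partial_z$, and let $D$ stand for either $r\partial_r$ or $z\partial_z$.

\begin{lemma}\label{Linear}
Let $\tilde\Omega$ be supported in $\cT$, with $|\tilde\Omega|\leq\varrho^{c}$ for some $c\in(0,1)$, and write $U[\tilde\Omega]=(\tilde Ar,-\tilde Bz)$. Given $x\in\cT$, set $\tilde\sigma=\sigma[\tilde\Omega]$ if $|x|\leq1$ and $\tilde\sigma=0$ otherwise. Then
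\[[\tilde A-\tilde\sigma]_{LL}(x)+[\tilde B-2\tilde\sigma]_{LL}(x)\leq C\varrho(x)^{c/2}.\]
If also $[\tilde\Omega]_{C^{j,\beta}}\leq\varrho^c$ on $\cT$, with $j\geq0$ and $0<\beta<1$, then $LL$ can be replaced by $C^{j+1,\beta}$. If $\tilde\Omega$ is locally Lipschitz and $|S\tilde\Omega|\leq C\varrho^c$, then $\sigma[S\tilde\Omega]=0$ and $U[S\tilde\Omega]=(rS\tilde A,-zS\tilde B)$.
\end{lemma}

\begin{proof}
Let $W=U[\tilde\Omega]-\tilde\sigma\Lambda$. On the ball of radius $|x|/2$ about $x$, \eqref{key} gives $|W|\leq C\varrho^c|x|$, and $|\nabla\times W|\leq C\varrho^c$. The interior log-Lipschitz estimate for the div-curl system, together with the vanishing of $W^r$ on the axis, gives $|W^r|\leq Cr\varrho^c\log(2+1/\theta)$ near $x$. By \eqref{cone}, we conclude that $|W^r|\leq Cr\varrho^{c/2}$ and $|W^z|\leq Cz\varrho^c$ near $x$. The two components solve the separate equations
\[(\Delta-r^{-2})W^r=-\partial_z\tilde\Omega,\qquad\Delta W^z=r^{-1}\partial_r(r\tilde\Omega),\]
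where $\Delta=\partial_{rr}+r^{-1}\partial_r+\partial_{zz}$. Apply interior log-Lipschitz or Schauder estimates at scale $r$, and use $r\leq Cz$. This proves the first two statements. The last one follows by differentiating $U[\tilde\Omega(\lambda\,\cdot)](x)=\lambda^{-1}U[\tilde\Omega](\lambda x)$ and $\sigma[\tilde\Omega(\lambda\,\cdot)]=\sigma[\tilde\Omega]$ at $\lambda=1$.
\end{proof}

\begin{proposition}\label{Conormal}
On $\cT$ we have
\begin{equation}\label{asym}
r\approx e^{(\gamma+a)\tau},\ \ z\approx e^{d\tau}\quad(\tau\leq0),\qquad\qquad r\approx z\approx e^{\gamma\tau}\quad(\tau\geq0),
\end{equation}
and $|D^jQ|\leq C_je^{-(1+\gamma)\tau}$ for every $j$. The map $(\xi,\tau)\mapsto(\log r,\log z)$ and its inverse have bounded derivatives of every positive order.
\end{proposition}

\begin{proof}
Everything is smooth where $\tau$ is bounded, so we only consider the two ends of $\cT$. By Lemma \ref{Linear}, $(A,B)$ converges exponentially in $\tau$, to $(a,2a)$ at one end and to $(0,0)$ at the other. This gives \eqref{asym}. In particular $re^{-(1+\gamma)\tau}\leq C\varrho^c$.

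\medskip
\emph{Step 1: Derivatives at scale $r$.} On both ends $v\approx1$, and we can use $\zeta=\log z$ as time:
\[\frac{d\log r}{d\zeta}=\frac{\gamma+A}{\gamma-B},\qquad\frac{d\tau}{d\zeta}=\frac1{\gamma-B}.\]
By Lemma \ref{Linear}, each right side is a constant plus a function whose log-Lipschitz norm in $\log r$ is $O(e^{-c|\zeta|})$. This bound is integrable in $\zeta$. Follow the trajectories to a fixed horizontal section of the end. Osgood's lemma shows that, for some $\beta\in(0,1)$, the functions $\xi$ and $\tau$ have uniformly bounded $C^\beta$ seminorms in $\log r$ on all horizontal sections. Following the trajectories over a vertical distance $O(r)$ extends these bounds to discs at scale $r$. By \eqref{Qform}, $[Q]_{C^\beta}\leq Ce^{-(1+\gamma)\tau}$.

Lemma \ref{Linear} now improves the log-Lipschitz bounds to $C^{1,\beta}$ bounds. The same argument, with Gr\"onwall's lemma, gives $[Q]_{C^{1,\beta}}\leq Ce^{-(1+\gamma)\tau}$. Iterating, we obtain the case $j=0$ of
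\begin{equation}\label{induct}
|(r\nabla)^iS^jQ|\leq C_{i,j}e^{-(1+\gamma)\tau}\qquad\text{for all }i\geq0.
\end{equation}

\emph{Step 2: Scaling derivatives.} Suppose that \eqref{induct} holds up to order $j$. Apply Lemma \ref{Linear} to $\Omega,S\Omega,\dots,S^j\Omega$. It gives $|(r\nabla)^iS^{j'}(A,B)|\leq C\varrho^c$ whenever $j'\leq j$ and $i+j'\geq1$. Equation \eqref{Qeq} can be written as
\[(\gamma-B)\,SQ=-(A+B)\,r\partial_rQ-(1+\gamma)Q.\]
Since $S$ commutes with $r\nabla$, this gives \eqref{induct} at order $j+1$. As $z\partial_z=S-r\partial_r$, we conclude that $|D^jQ|\leq C_je^{-(1+\gamma)\tau}$, and that $|D^j(A,B)|\leq C_j\varrho^c$ for $j\geq1$.

\medskip
\emph{Step 3: The coordinates.} In the variables $(\log r,\log z)$, the field $V$ is $(\gamma+A,\gamma-B)$. Its derivatives are integrable along trajectories, so the derivatives of its flow are bounded. Since $\Div V=3\gamma$, the Jacobian of $(\xi,\tau)\mapsto(\log r,\log z)$ is comparable in size to $e^{3\gamma\tau}/(r^2z)$. By \eqref{asym}, this is comparable to $1$.
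\end{proof}

\subsection{Proof of Theorem \ref{Main}}

By Proposition \ref{Conormal} and \eqref{ad}, on $\cT$ we have
\[|\Omega|+|D\Omega|\leq Cr^\alpha\quad(|x|\leq1),\qquad|\Omega|+|D\Omega|\leq C|x|^{-1/\gamma}\quad(|x|\geq1).\]
Since $r\leq Cz$ on $\cT$, the field $\nabla\times U=-\Omega e_\varphi$ is $O(r^\alpha)$ and its gradient is $O(r^{\alpha-1})$. It is also bounded, so it belongs to $C^\alpha(\R^3)$. By \eqref{key}, $|U|\leq C(1+|x|)^{1-1/\gamma}$. Interior Schauder estimates then give $\nabla U\in C^\alpha(\R^3)$ and $|\nabla U|\leq C(1+|x|)^{-1/\gamma}$.

The field $V\cdot\nabla V-(2\gamma-1)V$ is continuous, and it is a gradient away from the origin. So \eqref{momentum} holds on all of $\R^3$. As $\sigma[\Omega]=a$, the vorticity is not zero. Thus $U$ is an $(\alpha,\gamma)$-profile, and $|\omega(t)|_{L^\infty}=|\Omega|_{L^\infty}/(1-t)$. By (K2) and $\psi\geq0$, the field $V$ vanishes only at the origin.

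Finally, by \eqref{Qeq},
\[\gamma S\Omega+\Omega=A\Omega-A\,r\partial_r\Omega+B\,z\partial_z\Omega=O(|x|^{-1/\gamma-c})\qquad\text{as }|x|\to\infty.\]
Hence $\lambda^{1/\gamma}\Omega(\lambda x)$ converges as $\lambda\to\infty$, locally uniformly in $x\neq0$. The limit is homogeneous of degree $-1/\gamma$. It is not zero, because $\Omega\approx|x|^{-1/\gamma}$ for large $|x|$ on any trajectory with $k(\xi)\neq0$. Taking $\lambda=(1-t)^{-\gamma}$ completes the proof. \qed

\section{Localization}\label{Localization}

In this section we prove Theorem \ref{Finite}. We cut off the profile far from the origin and correct finitely many unstable directions.

\subsection{The equation for the perturbation}

We use the strain at the origin as a clock. Suppose that $\hat\Omega(x,s)=r\hat Q(x,s)$ solves
\begin{equation}\label{dynamic}
\partial_s\hat Q+\big(\gamma x+\lambda U[\hat\Omega]\big)\cdot\nabla\hat Q=-(1+\gamma)\hat Q,\qquad\lambda(s)=\frac a{\sigma[\hat\Omega(s)]}>0.
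\end{equation}
A direct computation shows that
\begin{equation}\label{physical}
\omega(x,t)=-e^s\,\hat\Omega(e^{\gamma s}x,s)\,e_\varphi,\qquad t=\int_0^s\lambda(s')e^{-s'}ds',
\end{equation}
solves \eqref{transport} with its Biot--Savart velocity. We look for
\[\hat\Omega=\Omega+\Omega_g,\qquad\Omega_g=re^{-(1+\gamma)\tau}g(\xi,\tau,s),\]
with $g$ supported in $I\times\R$. The transport field in \eqref{dynamic} is then $V+\lambda W_g$, where
\[W_g=U\big[\Omega_g-a^{-1}\sigma[\Omega_g]\,\Omega\big],\qquad\lambda=\frac a{a+\sigma[\Omega_g]}.\]
We write $W_g=(W_g^\xi,W_g^\tau)$ and $\partial=(\partial_\xi,\partial_\tau)$ in the coordinates $(\xi,\tau)$, in which $V=\partial_\tau$. Equation \eqref{dynamic} becomes
\begin{equation}\label{geq}
\partial_sg+\partial_\tau g+\lambda W_g\cdot\partial g=\lambda Kg+(1+\gamma)\lambda W_g^\tau g,\qquad Kg:=-W_g^\xi k'+(1+\gamma)W_g^\tau k.
\end{equation}
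For $0<\eta\leq\frac12$ and $j=0,1$, let $Y_j$ be the completion of $C_c^\infty(\operatorname{int}I\times\R)$ in the norm
\[\|g\|_j=\max_{|i|\leq j}\sup e^{-\eta\tau}|\partial^ig|.\]

\begin{lemma}\label{Wlemma}
If $\eta$ is small, then $|\sigma[\Omega_g]|\leq C\|g\|_0$ and
\begin{equation}\label{Wbound}
|\partial^jW_g|\leq Ce^{-2\eta|\tau|}\|g\|_j,\qquad j=0,1.
\end{equation}
The operator $K$ is compact on $Y_0$. For every $\eta'>0$ we have $\|Kg\|_1\leq\eta'\|g\|_1+C_{\eta'}\|g\|_0$.
\end{lemma}

\begin{proof}
By Proposition \ref{Conormal}, $|D^j\Omega_g|\leq C\varrho^c\|g\|_j$, with $c$ independent of $\eta\leq\frac12$. This bounds $\sigma[\Omega_g]$. The vorticity $\tilde\Omega$ of $W_g$ obeys the same bounds, and $\sigma[\tilde\Omega]=0$. Apply Lemma \ref{Linear} to $\tilde\Omega$ and to $S\tilde\Omega$. It shows that the coefficients of $W_g=\tilde A\,r\partial_r-\tilde B\,z\partial_z$ satisfy $|D^j(\tilde A,\tilde B)|\leq C\varrho^{c/2}\|g\|_j$. After the change of coordinates, this is \eqref{Wbound} for small $\eta$.

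On compact sets, Lemma \ref{Linear} also bounds $W_g$ in $C^{j,1/2}$ by $C\|g\|_j$. On the other hand, \eqref{Wbound} gives $e^{-\eta\tau}|\partial^jKg|\leq Ce^{-\eta|\tau|}\|g\|_j$. The last two claims follow from the Arzel\`a--Ascoli theorem and interpolation.
\end{proof}

Fix such an $\eta$. By \eqref{Wbound}, equation \eqref{geq} is locally well-posed in $Y_1$ for small data whose support stays away from $\partial I\times\R$. Indeed, the usual iteration along characteristics is bounded in $Y_1$ and contracts in $Y_0$. The local $C^{1,1/2}$ bound on $W_g$ and its decay in $\tau$ make the limit continuous in time with values in $Y_1$. The solution depends continuously on the data in the norm of $Y_0$. It continues for as long as it stays small in $Y_1$ and its support stays away from $\partial I\times\R$.

\subsection{The linearized operator}

We write \eqref{geq} as
\begin{equation}\label{semilinear}
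\partial_sg=\cL g+\mathcal N(g),\qquad\cL=-\partial_\tau+K,\qquad\|\mathcal N(g)\|_0\leq C\|g\|_1^2.
\end{equation}
The operator $-\partial_\tau$ generates a strongly continuous semigroup on $Y_0$ of norm $e^{-\eta s}$. A compact perturbation of the generator does not change the essential growth bound. In any closed half-plane to the right of that bound, the spectrum consists of finitely many eigenvalues of finite multiplicity, and the semigroup splits accordingly \cite[Sections IV.2 and V.3]{EN}. Hence there are numbers $0<\mu_-<\mu<\mu_+<\eta$ and a finite rank projection $P$ commuting with $e^{s\cL}$ such that
\begin{equation}\label{dichotomy}
\|e^{s\cL}(1-P)g\|_0\leq Ce^{-\mu_+s}\|g\|_0,\qquad(\cL q,q)\geq-\mu_-|q|^2\quad\text{for }q\in PY_0,
\end{equation}
for a suitable inner product on $PY_0$. By density, there is a finite-dimensional space $\mathcal F\subset C_c^\infty(\operatorname{int}I\times\R)$ which $P$ maps bijectively onto $PY_0$.

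\subsection{Constructing the solution}

\begin{proof}[Proof of Theorem \ref{Finite}]
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Let $L$ be large and set $\eps_0=e^{-\eta L}$. For $q\in PY_0$ with $|q|\leq\eps_0$, we solve \eqref{geq} with
\[g(0)=-k(\xi)\chi(\tau-L)+f_q,\]
where $f_q\in\mathcal F$ is chosen so that $Pg(0)=q$. Then $\|g(0)\|_1\leq C\eps_0$, and $k+g(0)$ vanishes for large $\tau$. Also, $\xi$ stays in a fixed compact subset of $\operatorname{int}I$ on the support of $g(0)$.

Suppose that on some time interval starting at $0$ we have
\begin{equation}\label{boot}
|Pg(s)|\leq\eps_0e^{-\mu s},\qquad\|g(s)\|_1\leq\eps_0^{2/3}e^{-\mu s}.
\end{equation}
Then $\|\mathcal N(g)\|_0\leq C\eps_0^{4/3}e^{-2\mu s}$. Duhamel's formula for $(1-P)g$ and \eqref{dichotomy} give $\|g(s)\|_0\leq C\eps_0e^{-\mu s}$. Next, integrate \eqref{geq} and its first derivatives along characteristics. By Lemma \ref{Wlemma},
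\[\|g(s)\|_1\leq e^{-\eta s}\|g(0)\|_1+\int_0^se^{-\eta(s-s')}\Big(\frac{\eta-\mu}2\|g\|_1+C\|g\|_0+C\|g\|_1^2\Big)ds'.\]
It follows that $\|g(s)\|_1\leq C\eps_0e^{-\mu s}$, which improves the second bound in \eqref{boot} when $L$ is large. By \eqref{Wbound}, the support moves by at most $C\eps_0$ in $\xi$. So the solution exists and satisfies \eqref{boot} until the first time $s_q\in[0,\infty]$ at which $e^{\mu s}|Pg(s)|=\eps_0$.

If $s_q$ is finite, then \eqref{semilinear} and \eqref{dichotomy} give, at that time,
\[\frac d{ds}\big|e^{\mu s}Pg\big|^2\geq2(\mu-\mu_-)\eps_0^2-C\eps_0^{7/3}>0.\]
Suppose that every $s_q$ is finite. Then $s_q$ is continuous in $q$, and $q\mapsto e^{\mu s_q}Pg(s_q)$ is a retraction of a ball onto its boundary. This contradicts Brouwer's theorem. So $s_q=\infty$ for some $q$. (If $P=0$, this is immediate.)

For this $q$, \eqref{boot} holds for all $s\geq0$, and $\lambda=1+O(e^{-\mu s})$. Formula \eqref{physical} defines an Euler solution on a finite interval $[0,T)$, and $(T-t)e^s=1+O(e^{-\mu s})$. Its vorticity is compactly supported. It is $C^\alpha$ by the argument in the proof of Theorem \ref{Main}, and at $t=0$ it is smooth away from the origin. So the velocity belongs to $C^{1,\alpha}\cap L^2$. Finally, $|\Omega_g(s)|_{L^\infty}\leq Ce^{-\mu s}$, and $\Omega$ and $S\Omega$ are bounded. This gives the stated convergence.
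\end{proof}

\section{Conclusion}

Apart from the critical line, the only restriction on the exponents of a self-similar singularity without swirl is the one imposed by incompressibility and the transport of $\omega/r$. On the critical line, the proof of Theorem \ref{Obstruction} shows that a profile would carry a set of particles of positive length on the axis into the singular point. We do not know whether this can happen. It would also be interesting to find the corresponding range in higher dimensions, where the argument of Section \ref{Elliptic} would have to allow a larger ratio between the speeds inside and outside the jet.

\end{document}
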